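\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\R}{{\mathbb R}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\osc}{\operatorname*{ess\,osc}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[H\"older continuity for degenerate cross-diffusion systems]{H\"older
continuity of solutions to degenerate cross-diffusion systems from thin films
and population dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A degenerate cross-diffusion system for two densities, each driven by the
gradient of its own linear pressure, is studied. It contains the thin film
Muskat problem, a model for seawater intrusion, and the generalized
Busenberg-Travis population model. The diffusion matrix is not symmetric, and it
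is singular wherever one of the densities vanishes. It is proved that every
bounded weak solution is H\"older continuous, in any space dimension, for all
positive coefficients with positive determinant, and up to a smooth no-flux
boundary. This extends the Caffarelli-Friedman theorem for the porous-medium
equation to the coupled system. Consequences are smoothness where both densities
are positive, an upper bound in terms of the mass only, and uniform exponential
convergence to the steady state. The proofs combine several entropies, one of
which remains nondegenerate at the vacuum of one species.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

The regularity theory for scalar diffusion equations rests on comparison and
truncation arguments, and both are lost when two unknowns move along each other's
gradients. Bounded weak solutions to uniformly parabolic systems may develop
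discontinuities \cite{StJo95}, and the general theory gives regularity only
outside a singular set \cite{GiSt82}. The boundedness-by-entropy method
\cite{BDPS10,Jue15} shows that convex Lyapunov functionals can replace the maximum
principle. J\"ungel and Zamponi \cite{JuZa16} developed it for two species with
affine diffusivities, where the construction of such functionals becomes an
algebraic problem. In this paper, that idea is used to control the oscillation
of solutions instead of their size. This settles the question of continuity for
the two-species analogue of the quadratic porous-medium equation.

\subsection{Setting}

The equations for the nonnegative densities $u=(u_1,u_2)^\top$ read
\begin{equation}\label{1.eq}
  \pa_t u_i=\diver(u_i\na p_i),\quad p_i=a_{i1}u_1+a_{i2}u_2,\quad i=1,2,
\end{equation}
in an open subset of $\R^d\times\R$, $d\ge1$. Throughout the paper, the
coefficients satisfy
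\begin{equation}\label{1.a}
  a_{ij}>0\quad\mbox{for }i,j=1,2,\qquad a_{11}a_{22}>a_{12}a_{21}.
\end{equation}
Equivalently, $\pa_tu=\diver(A(u)\na u)$ with $A_{ij}(u)=a_{ij}u_i$. The second
condition in \eqref{1.a} says that the system is parabolic for $u_1,u_2>0$. One
eigenvalue of $A(u)$ vanishes on the coordinate axes, and both vanish at the
origin. In a bounded domain $\Omega$ with exterior unit normal $\nu$, we impose
\begin{equation}\label{1.bic}
  u_i\na p_i\cdot\nu=0\quad\mbox{on }\pa\Omega,\qquad u(0)=u^0\quad\mbox{in }\Omega.
\end{equation}

A \emph{bounded weak solution} in $\Omega\times I$, with $I$ a bounded interval, is
a function $u\in L^\infty(\Omega\times I;\R^2)\cap L^2(I;H^1(\Omega;\R^2))$ with
nonnegative components that solves \eqref{1.eq} in the sense of distributions.
For the no-flux problem, the test functions need not vanish on $\pa\Omega$. No
entropy inequality is part of the definition. Functions that agree almost
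everywhere are identified.

The best known example is the thin film Muskat problem \cite{EMM12},
$$
  a_{11}=1+R,\quad a_{12}=R,\quad a_{21}=a_{22}=\mu R,\qquad R,\mu>0,
$$
in which $u_1$ and $u_2$ are the heights of two superposed fluid layers in a porous
medium. The same equations describe seawater intrusion in an unconfined aquifer
\cite{JaMo14}. In population dynamics, \eqref{1.eq} generalizes the model of
Busenberg and Travis \cite{BuTr83}, and it arises from interacting particle
systems when the random motion is neglected \cite{CDJ19,GaSe14}.

Classical solutions to the thin film Muskat problem with positive data exist
locally in time \cite{EMM12}. Global weak solutions were constructed in
\cite{ELM11,LaMa13} in one dimension and in \cite{AIJM18} in several dimensions.
Lauren\c{c}ot and Matioc \cite{LaMa22,LaMa23a} found an infinite family of
polynomial entropies and deduced that \eqref{1.eq}-\eqref{1.bic} has a global
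bounded weak solution for all bounded nonnegative data in a smooth bounded domain.
They also proved weak-strong uniqueness \cite{LaMa23b}.

If $u_2=0$, the system reduces to the porous-medium equation, whose solutions are
H\"older continuous by the theorem of Caffarelli and Friedman \cite{CaFr80}. For
the coupled system, to our knowledge, continuity has been open even in one space
dimension, and the existing theory for systems does not cover it. The results of
\cite{BRZ22,GiSt82} allow for a singular set and require nondegenerate diffusion.
The everywhere regularity theorems of \cite{LeNg06,Wie92} concern diffusion
matrices whose eigenvalues are comparable to each other. Bothe \cite{Bot26} recently
obtained global strong solutions to the ternary Maxwell-Stefan system, which is
nondegenerate. The particular difficulty of \eqref{1.eq} is that, near
the vacuum of one species, the two eigenvalues of $A(u)$ define time scales whose
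ratio is unbounded.

\subsection{Main results}

The first theorem is an interior estimate, stated in the form dictated by the
scaling of the equations.

\begin{theorem}[H\"older continuity]\label{thm.int}
Let \eqref{1.a} hold. There exist $\gamma\in(0,1)$ and $C>0$, depending only on $d$
and $(a_{ij})$, with the following property. If $u$ is a bounded weak solution to
\eqref{1.eq} in $B_{2r}(x_0)\times(t_0-4r^2/M,t_0)$ and $|u|\le M$, then
\begin{equation}\label{1.hol}
  |u(x,t)-u(y,s)|\le CM\bigg(\frac{|x-y|+\sqrt{M|t-s|}}{r}\bigg)^\gamma
\end{equation}
for all $(x,t)$, $(y,s)\in B_r(x_0)\times(t_0-r^2/M,t_0)$. Moreover, $u$ is of class
$C^\infty$ in the open set where $u_1u_2>0$.
\end{theorem}

Neither positivity nor smallness is assumed, and the theorem applies to all bounded
weak solutions, however they were constructed. H\"older continuity is the right
scale of regularity: already for $u_2=0$, solutions need not be $C^1$, and they need
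not be Lipschitz continuous if $d\ge2$ \cite{ArGr93}. Letting $r\to\infty$ in
\eqref{1.hol} shows that bounded solutions in $\R^d\times(-\infty,0)$ are constant.

As in \cite{JuZa16}, we look for functions $h$ such that $h''(u)A(u)$ is positive
semidefinite. The first family consists of the functions $(w(u)-L)_+^N$, where the
gradient of $w$ is a left eigenvector of $A(u)$ for the larger eigenvalue. They are
subsolutions to a scalar equation. Since the level lines of $w$ are strictly
curved, an alternative follows: either the supremum of $w(u)$ drops in a smaller
cylinder, or $u$ is close in $L^2$ to a nonzero constant.

That constant may lie on an axis, say $u_2=0$, where the Boltzmann entropy is
singular. We replace it by an entropy built from one density and the total pressure.
In the normalization $a_{12}=a_{21}=1$, it reads
\begin{equation}\label{1.h}
  h_1(u)=(a_{11}a_{22}-1)u_1\log u_1+(p_1+p_2)\log(p_1+p_2).
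\end{equation}
This function is smooth and uniformly convex near the positive $u_1$-axis, and its
dissipation controls $|\na p_1|^2$ without any weight. The pressure $p_1$ then
behaves like a solution to the heat equation, while $u_2$ behaves, on a much longer
time scale, like a solution to the porous-medium equation. A family of scalar
entropies prevents $u_2$ from concentrating during short time intervals, which allows
us to iterate the two comparisons together.

Several ingredients have precedents. Invariant regions bounded by eigenvector curves
go back to \cite{CCS77}, scalar auxiliary functions were used in
\cite{LeNg06,Wie92}, and the powers of $w$ play the role of the polynomial entropies
of \cite{LaMa22,LaMa23a}. The use of the weak Harnack inequality follows Caffarelli
\cite{Caf82}, the linearization argument is that of partial regularity theory
\cite{GiSt82}, relative entropies were used for Caccioppoli inequalities in
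\cite{BRZ22}, and intrinsic time scales are taken from \cite{DiFr85}. Two of our
scalar entropies are versions of the logarithmic functional in
\cite[Section 3]{JuZa16}. We have not found \eqref{1.h} or the two-scale
iteration in the literature.

The second result extends the estimate to the boundary.

\begin{theorem}[Continuity up to the boundary]\label{thm.bdry}
Let \eqref{1.a} hold and let $\Omega$ be a bounded domain with smooth boundary. There
exist $\gamma\in(0,1)$, $C>0$, and $r_\Omega>0$, depending only on $\Omega$ and
$(a_{ij})$, with the following property. If $r\le r_\Omega$ and $u$ is a bounded weak
solution to the no-flux problem in $\Omega\times(t_0-r^2/M,t_0)$ with $|u|\le M$, then
\eqref{1.hol} holds for all $x,y\in\overline\Omega$ and $s,t\in[t_0-r^2/(2M),t_0]$.
\end{theorem}

In particular, the solutions of \cite{LaMa22,LaMa23a} are continuous in
$\overline\Omega\times(0,\infty)$. Combining the estimate with the conservation of
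mass gives the third result.

\begin{theorem}[Smoothing effect and uniform convergence]\label{thm.time}
Under the assumptions of Theorem \ref{thm.bdry}, let $u$ be a bounded weak solution to
\eqref{1.eq}-\eqref{1.bic} in $\Omega\times(0,T)$ for every $T>0$. Then, with
$C=C(\Omega,(a_{ij}))$,
\begin{equation}\label{1.smooth}
  \|u(t)\|_{L^\infty(\Omega)}\le C\Big(\|u^0\|_{L^1(\Omega)}^{2/(d+2)}\,t^{-d/(d+2)}
  +\|u^0\|_{L^1(\Omega)}\Big),\quad t>0.
\end{equation}
If both components of the mean value $\bar u$ of $u^0$ are positive, then
$u(t)\to\bar u$ in $L^\infty(\Omega)$ at an exponential rate. Consequently, $u$ is
strictly positive and smooth in $\Omega\times(T_0,\infty)$ for some $T_0>0$.
\end{theorem}

Exponential convergence in $L^2$ was shown for the one-dimensional thin film Muskat
problem in \cite{ELM11}; the new point is the uniform norm. Our results do not decide
whether weak solutions are unique or whether a positive solution can touch zero in
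finite time. They show that singularities can occur only where a density vanishes,
and that the solution remains H\"older continuous there.

Sections \ref{sec.int}, \ref{sec.bdry}, and \ref{sec.time} contain the proofs of the
three theorems. The Appendix provides the estimate for the scalar porous-medium
equation that is needed in Section \ref{sec.int}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm.int}}\label{sec.int}

Replacing $u_1$ by $a_{21}u_1$ and $u_2$ by $a_{12}u_2$, we may assume that
$$
  p_1=\alpha u_1+u_2,\quad p_2=u_1+\beta u_2,\qquad \alpha,\beta>0,\quad\alpha\beta>1.
$$
Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $d$,
$\alpha$, $\beta$. We set $\R^2_+=[0,\infty)^2$. For $z=(x,t)$, let
$Q_r(z)=B_r(x)\times(t-r^2,t)$ and $Q_r=Q_r(0)$. The mean value of $f$ over $Q_r(z)$
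is denoted by $(f)_{z,r}$, and
$$
  E(f;z,r)=\big(|f-(f)_{z,r}|^2\big)_{z,r}^{1/2}.
$$
The system is invariant under translations and under the scaling
\begin{equation}\label{2.scal}
  u(x,t)\mapsto \ell\,u(rx,\ell r^2t),\qquad \ell,r>0.
\end{equation}

A bounded weak solution satisfies $\pa_tu\in L^2(H^{-1})$. Hence it is continuous in
time with values in $L^2_{\rm loc}$, and mollification gives the chain rule
\begin{equation}\label{2.chain}
  \frac{d}{dt}\int h(u)\zeta\,dx+\int\zeta\,\na u:h''(u)A(u)\na u\,dx
  =-\int\big(h'(u)A(u)\na u\big)\cdot\na\zeta\,dx
\end{equation}
for $h\in C^2(\R^2_+)$ and test functions $\zeta=\zeta(x)$. It also holds for
$h=G(u_2)$ if $G'$ is Lipschitz continuous. Below, ``Aubin-Lions lemma'' refers to
\cite[Corollary 4]{Sim87}.

\subsection{Construction of the entropies}

\begin{lemma}\label{lem.w}
There exist smooth positive functions $w$ and $\Lambda$ on $\R^2_+\setminus\{0\}$,
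homogeneous of degree one, and an integer $N\ge3$ such that for
$u\in\R^2_+\setminus\{0\}$ and $\xi\in\R^2$:
\begin{itemize}
\item[\rm(i)] $w'(u)A(u)=\Lambda(u)w'(u)$.
\item[\rm(ii)] For every $L>0$, the function $h_L=(w-L)_+^N$ satisfies
$\xi^\top h_L''(u)A(u)\xi\ge0$.
\item[\rm(iii)] If $w'(u)\xi=0$ and $\xi\ne0$, then $\xi_1\xi_2\neq0$. If, in addition,
$u_1u_2>0$, then $\xi^\top w''(u)A(u)\xi>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\kappa\mapsto u_1(\alpha\kappa-1)-u_2\kappa(\beta-\kappa)$ is nonpositive
at $1/\alpha$ and nonnegative at $\beta$. At any positive zero, its derivative equals
$u_2\kappa+u_1/\kappa>0$. Thus it has a unique positive zero
$\kappa(u)\in[1/\alpha,\beta]$, which is smooth and homogeneous of degree zero. With
$e=(\kappa,-1)^\top$, we have
$$
  (1,\kappa)A=\Lambda(1,\kappa),\quad Ae=\lambda e,\qquad
  \Lambda=\alpha u_1+\kappa u_2,\quad\lambda=(\alpha\beta-1)\frac{u_1u_2}{\Lambda}.
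$$
We define
$$
  w(u)=(u_1+u_2)\exp\bigg(\int_0^{u_2/(u_1+u_2)}
  \frac{\kappa(1-s,s)-1}{1-s+s\kappa(1-s,s)}\,ds\bigg).
$$
Then $w'=w\,(u_1+\kappa u_2)^{-1}(1,\kappa)$, which proves (i). Implicit
differentiation of $\kappa$ yields
$$
  e^\top w''e=\frac{w\,(\pa_2\kappa-\kappa\pa_1\kappa)}{u_1+\kappa u_2}
  =\frac{w}{u_1+\kappa u_2}\,
  \frac{\kappa\big((\beta-\kappa)+(\alpha\kappa-1)\big)}{u_2\kappa+u_1/\kappa}>0,
$$
since $\beta-\kappa$ and $\alpha\kappa-1$ are nonnegative and do not vanish together.
The kernel of $w'$ is spanned by $e$, and (iii) follows.

For (ii), write $\xi=s_1e+s_2u$, so that $w'\xi=s_2w$. We have $w''u=0$ by
homogeneity, and $Au=\chi e+\Lambda u$ with
$\chi=u_1u_2(p_1-p_2)/(u_1+\kappa u_2)$. Since $|\chi|\le C\lambda|u|$,
$\lambda\le C|u|$, and $e^\top w''e\le C/|u|$, Young's inequality gives
$$
  \xi^\top w''A\xi=(e^\top w''e)(\lambda s_1^2+\chi s_1s_2)\ge-C|u|^2s_2^2
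  \ge-C(w'\xi)^2.
$$
Therefore,
$\xi^\top h_L''A\xi\ge N(w-L)_+^{N-2}\big((N-1)\Lambda-Cw\big)(w'\xi)^2$, which is
nonnegative for sufficiently large $N$.
\end{proof}

We set $w(0)=0$ and fix the constants
$$
  M_0=\max\{|u|:w(u)\le1\},\qquad m_0=\tfrac12\min\{\max(u_1,u_2):w(u)=1\}.
$$
In the rest of this section, a \emph{solution} is a bounded weak solution with
$w(u)\le1$. The next estimate comes from \eqref{1.h}. Note that it allows
$\bar u_2=0$.

\begin{lemma}\label{lem.cacc}
Let $u$ be a solution in $Q_1$ and let $\bar u\in\R^2_+$ satisfy $|\bar u|\le M_0$ and
$\bar u_1\ge m>0$. Then
$$
  \sup_{-1/2\le t\le0}\int_{B_{1/2}}|u-\bar u|^2dx
  +\int_{-1/2}^0\int_{B_{1/2}}\big(|\na p_1|^2+u_2|\na u_2|^2\big)dxdt
  \le C(m)\int_{Q_1}|u-\bar u|^2dxdt.
$$
If also $\bar u_2\ge m$, the same bound holds for
$\int_{-1/2}^0\int_{B_{1/2}}|\na u|^2dxdt$.
\end{lemma}

\begin{proof}
Let $q=p_1+p_2=(1+\alpha)u_1+(1+\beta)u_2$, and let $\bar q$ be its value at $\bar u$.
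Set $\vartheta=(1+\alpha)u_1/q\in[0,1]$, with $\vartheta=1$ where $q=0$. Then
$\pa_tq=\diver(qX)$ with $X=\vartheta\na p_1+(1-\vartheta)\na p_2$. We use the relative
form of \eqref{1.h},
$$
  h_1(u|\bar u)=(\alpha\beta-1)H(u_1|\bar u_1)+H(q|\bar q),\qquad
  H(y|\bar y)=y\log\frac{y}{\bar y}-y+\bar y.
$$
Apply \eqref{2.chain} with $u_1+\eps$ and $q+\eps$ in the first arguments of $H$, and
let $\eps\to0$. Dominated convergence applies, and we recall that $\na u_1=0$ a.e.\ on
$\{u_1=0\}$ and $\na u=0$ a.e.\ on $\{q=0\}$. We obtain
$\pa_th_1(u|\bar u)+\mathcal D_1=\diver J$, where
$$
  \mathcal D_1=(\alpha\beta-1)\na u_1\cdot\na p_1+\na q\cdot X,\qquad
  J=(\alpha\beta-1)u_1\log\frac{u_1}{\bar u_1}\na p_1+q\log\frac{q}{\bar q}\,X.
$$
Because of $(\alpha\beta-1)u_1=\beta p_1-p_2$, the mixed terms cancel:
\begin{equation}\label{2.D}
  \mathcal D_1=(\beta+\vartheta)|\na p_1|^2+(1-\vartheta)|\na p_2|^2.
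\end{equation}
As $1-\vartheta\ge cu_2$ and $u_2$ is a linear combination of $p_1$ and $p_2$, we have
$\mathcal D_1\ge c(|\na p_1|^2+u_2|\na u_2|^2)$.

For $0\le y\le C$ and $m\le\bar y\le C$, the function $H(y|\bar y)$ is comparable to
$(y-\bar y)^2$, and $|y\log(y/\bar y)|\le C(m)|y-\bar y|$. Hence $h_1(u|\bar u)$ is
comparable to $|u-\bar u|^2$, and $|J|\le C(m)|u-\bar u|\mathcal D_1^{1/2}$. Testing with
the square of a space-time cutoff and using Young's inequality proves the first claim.
For the second one, add the estimate with the indices interchanged, which controls
$\na p_2$.
\end{proof}

\subsection{Reduction to almost constant solutions}

\begin{proposition}\label{prop.alt}
For every $\eps_0>0$, there exists $\rho\in(0,\frac12]$ such that each solution in $Q_2$
satisfies at least one of the following statements:
\begin{itemize}
\item[\rm(a)] $w(u)\le1-\rho$ a.e.\ in $Q_\rho$;
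\item[\rm(b)] $\|u-u^*\|_{L^2(Q_1)}\le\eps_0$ for some $u^*\in\R^2_+$ with $w(u^*)=1$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that there are solutions $u^n$ violating both statements with $\rho=1/n$. By
\eqref{2.chain} and Lemma \ref{lem.w}, $y_n=2^{-N}-h_{1/2}(u^n)\ge0$ is a weak
supersolution to $\pa_ty=\diver(\Lambda_n\na y)$. Here $\Lambda_n=\Lambda(u^n)$ where
$w(u^n)>1/2$, and $\Lambda_n=1$ elsewhere, so that $c\le\Lambda_n\le C$. The weak Harnack
inequality \cite{Tru68} states that, for $0<\tau<1$,
$$
  \int_{-1}^{-\tau}\int_{B_1}y_n\,dxdt\le C(\tau)
  \operatorname*{ess\,inf}_{B_1\times(-\tau/2,0)}y_n.
$$
The right-hand side tends to zero because (a) fails. Since $\tau$ is arbitrary and $y_n$
is bounded, $w(u^n)\to1$ in $L^1(Q_1)$.

Lemma \ref{lem.cacc}, rescaled and applied with any fixed positive $\bar u$, bounds
$\na u^n$ in $L^2(Q_1)$. By the Aubin-Lions lemma, a subsequence converges strongly in
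$L^2(Q_1)$, with weakly convergent gradients, to a solution $u$ with $w(u)=1$. Then
$w'(u)\pa_{x_j}u=0$, and \eqref{2.chain} with $h=h_{1/2}$ shows that
$\na u:w''(u)A(u)\na u=0$ a.e. By Lemma \ref{lem.w} (iii), $\na u=0$ a.e.\ on
$\{u_1u_2>0\}$. On $\{u_i=0\}$, we have $\na u_i=0$ a.e., and (iii) again gives $\na u=0$.
By the equation, $u$ is constant. This contradicts the failure of (b).
\end{proof}

\subsection{Linearization on parabolic cylinders}

Near the $u_1$-axis, we use the variables $p=p_1$ and $v=u_2$. With
$\delta=\beta-1/\alpha>0$, they solve
\begin{align}
  \pa_tp&=\diver\big((\alpha u_1+v/\alpha)\na p+\delta v\na v\big),\label{2.p}\\
  \pa_tv&=\diver\big(v(\delta\na v+\alpha^{-1}\na p)\big).\label{2.v}
\end{align}
For parameters $0<\eta\le\sigma_*\le1$ and $0<\eps\le1$, we consider the condition
\begin{equation}\label{2.H}
  E(p;z,r)\le\eps\eta,\quad E(v;z,r)\le\eta,\quad (u_1)_{z,r}\ge m_0,\quad
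  (v)_{z,r}\le\sigma_*.
\end{equation}
It implies that $E(u;z,r)\le C\eta$.

\begin{lemma}\label{lem.lin}
{\rm(i)} For every $m>0$, there exist $\theta_m\in(0,\frac14]$ and $\eta_m>0$ such that
each solution in $Q_1$ with $(u_1)_{0,1},(u_2)_{0,1}\ge m$ and
$E(u;0,1)\le\eta\le\eta_m$ satisfies $E(u;0,\theta_m)\le\eta/2$.

{\rm(ii)} There exists $\theta'\in(0,\frac14]$ such that for all $\theta\le\theta'$ and
$\eps\in(0,1]$, the following holds if $\sigma_*$ is sufficiently small: each solution
in $Q_1$ that fulfills \eqref{2.H} with $z=0$, $r=1$ satisfies
$E(p;0,\theta)\le\eps\eta/2$.
\end{lemma}

\begin{proof}
(i) Fix $\theta\le1/4$ and suppose that the conclusion fails for solutions $u^n$ and
numbers $\eta_n\to0$. For a subsequence, $\bar u^n=(u^n)_{0,1}\to\bar u$, and
$u^n\to\bar u$ in $L^2(Q_1)$. By Lemma \ref{lem.cacc} and the Aubin-Lions lemma, a
subsequence of $(u^n-\bar u^n)/\eta_n$ converges in $L^2(Q_{1/2})$, with weakly
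convergent gradients, to a solution $W$ of $\pa_tW=A(\bar u)\Delta W$, and
$\|W\|_{L^2(Q_{1/2})}\le C$. The matrix $A(\bar u)$ has distinct positive eigenvalues and
$\bar u$ lies in a compact set determined by $m$. The system thus decouples into two heat
equations, and $E(W;0,\theta)\le C(m)\theta$. This is a contradiction if
$C(m)\theta<1/2$.

(ii) Fix $\theta\le 1/4$ and $\eps$, and suppose that the conclusion fails along a
sequence with $\sigma_*\to0$. For a subsequence, $u^n\to(\bar u_1,0)$ in $L^2(Q_1)$ with
$m_0\le\bar u_1\le M_0$. By Lemma \ref{lem.cacc}, the gradients of
$P_n=(p^n-(p^n)_{0,1})/\eta_n$ and the functions $\sqrt{v^n}\na v^n/\eta_n$ are bounded
in $L^2(Q_{1/2})$. Hence $v^n\na v^n/\eta_n$ is bounded in $L^2(Q_{1/2})$ and tends to
zero in $L^1(Q_{1/2})$. In view of \eqref{2.p}, a subsequence of $P_n$ converges in
$L^2(Q_{1/2})$ to a solution of $\pa_tP=\alpha\bar u_1\Delta P$ with
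$\|P\|_{L^2(Q_{1/2})}\le C\eps$. Thus $E(P;0,\theta)\le C\theta\eps$, a contradiction if
$C\theta<1/2$.
\end{proof}

\subsection{Decay of the slow variable}

When $v$ is small, it hardly changes during a time interval of length one. Its
oscillation decreases only if \eqref{2.H} is known on a much longer interval.

\begin{lemma}\label{lem.slow}
There exists $\theta''\in(0,\frac1{16}]$ such that for every $\theta\le\theta''$, there is
$\eps\in(0,1]$ with the following property. Let $0<\eta\le\sigma_*\le\eps$, and let $u$
be a solution in $B_1\times(-1-1/\eta,0)$ that fulfills \eqref{2.H} with $r=1$ and
$z=(0,t)$ for all $t\in[-1/\eta,0]$. Then $E(v;0,\theta)\le\eta/2$.
\end{lemma}

\begin{proof}
The constants in Steps 1 and 2 do not depend on $\theta$, $\eps$, $\eta$, or $\sigma_*$.
Norms in space refer to $B_{1/2}$.

{\em Step 1: the time scale.} Fix a nonnegative $\varphi\in C_c^\infty(B_{1/2})$ with
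integral one, and let $b(t)=\int v(t)\varphi\,dx$. We apply Lemma \ref{lem.cacc} on each
cylinder $Q_1((0,t))$, with $\bar u$ the mean value over that cylinder. This gives
\begin{equation}\label{2.win}
  \|v(t)-b(t)\|_{L^2}\le C\eta,\qquad \int_I\|\na p\|_{L^2}^2dt\le C\eta^2(|I|+1)
\end{equation}
for all $t\in[-1/\eta,0]$ and all intervals $I\subset[-1/\eta,0]$. By \eqref{2.v},
$$
  |b'|=\bigg|\frac\delta2\int(v^2-b^2)\Delta\varphi\,dx
  -\frac1\alpha\int v\na p\cdot\na\varphi\,dx\bigg|
  \le C(b+\eta)\big(\eta+\|\na p\|_{L^2}\big).
$$
The integral of the last factor over $I$ is at most $C\eta(|I|+1)$. Set
$$
  b_0=b(0),\qquad\sigma=b_0+\eta.
$$
Then $\eta\le\sigma\le C\eps$, and we may assume that $\sigma\le1/2$. Gronwall's lemma
gives $b+\eta\le C\sigma$ on $[-1/\eta,0]$. Inserting this bound, we find that
$|b(t)-b_0|\le C\eta$ for $|t|\le1/\sigma$. Consequently,
\begin{equation}\label{2.C1}
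  \|v(t)-b_0\|_{L^2}\le C_1\eta\quad\mbox{for }t\in[-1/\sigma,0],
\end{equation}
where $C_1=C_1(d,\alpha,\beta)$.

{\em Step 2: scalar entropies.} Let $G\ge0$ have a Lipschitz continuous derivative and
satisfy
\begin{equation}\label{2.G}
  0\le yG''(y)\le1,\qquad|yG'(y)|\le|y-b_0|+\eta\quad\mbox{for }y\ge0.
\end{equation}
We test \eqref{2.v} with $G'(v)\zeta^2$, where $\zeta\in C_c^\infty(B_{1/2})$ and
$0\le\zeta\le1$. The term containing $vG'(v)\na v\cdot\na\zeta^2$ is integrated by parts,
using $|\int_{b_0}^vyG'(y)dy|\le(|v-b_0|+\eta)^2$. Young's inequality in the other terms
gives
\begin{equation}\label{2.ent}
  \frac{d}{dt}\int G(v)\zeta^2dx+\frac\delta2\int vG''(v)|\na v|^2\zeta^2dx\le
  F(t):=C(\zeta)\big(\|\na p\|_{L^2}^2+\eta^2\big)
\end{equation}
on $[-1/\sigma,0]$, where we used \eqref{2.C1}. By \eqref{2.win},
$\int_IF\,dt\le C(\zeta)\eta^2(|I|+1)$. In this step, we take $\zeta=1$ in $B_{1/4}$.

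First, let $G(\sigma)=G'(\sigma)=0$ and $G''(y)=\sigma/((y+\eps')(y+\sigma))$ with
$\eps'>0$. Then $|yG'(y)|\le y|\log(2y/(y+\sigma))|\le|y-\sigma|$, so \eqref{2.G} holds.
Moreover, $G(y)\le H(y|\sigma)\le(y-\sigma)^2/\sigma$. Integrating \eqref{2.ent} and
letting $\eps'\to0$, we obtain
\begin{equation}\label{2.grad}
  \int_{-1/\sigma}^0\int_{B_{1/4}}\frac{\sigma}{v+\sigma}|\na v|^2dxdt
  \le C\frac{\eta^2}{\sigma}.
\end{equation}

Second, for $k\ge2\sigma$, let $G_k(y)=y-k-k\log(y/k)$ if $y>k$ and $G_k(y)=0$ otherwise.
Since $yG_k'(y)=(y-k)_+$, condition \eqref{2.G} holds. With
$\phi=(\sqrt v-\sqrt k)_+$, we have
$$
  \phi^2\le G_k(v)\le2\phi^2,\qquad vG_k''(v)|\na v|^2=4k|\na\phi|^2,\qquad
  k\phi^2\le|v-b_0|^2.
$$
By \eqref{2.C1}, the set $\{x\in B_{1/2}:v(x,t)>k\}$ has measure at most $C(\eta/k)^2$. We
apply the Faber-Krahn inequality
$\int f^2dx\le C|\{f\ne0\}|^{2/d}\int|\na f|^2dx$ to $f=\phi\zeta$. Then \eqref{2.ent} shows
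that $Y=\int G_k(v)\zeta^2dx$ satisfies
$$
  Y'+\Gamma Y\le CF,\qquad Y(-1/\sigma)\le C\eta^2/k,\qquad\Gamma=ck(k/\eta)^{4/d}.
$$
Extending $F$ by zero, we have for $t\in[-1/(2\sigma),0]$,
$$
  Y(t)\le C\frac{\eta^2}{k}e^{-\Gamma/(2\sigma)}
  +C\int_0^\infty e^{-\Gamma\tau}F(t-\tau)d\tau.
$$
Since $e^{-\Gamma/(2\sigma)}\le2\sigma/\Gamma\le k/\Gamma$, it follows that
$\int_IYdt\le C\eta^2/\Gamma$ for every interval $I\subset[-1/(2\sigma),0]$ of length one.
On $\{2k<v\le4k\}$, we have $v^2\le CkG_k(v)$. Summing over $k=2^jK\sigma$, $j\ge0$, gives
\begin{equation}\label{2.tail}
  \int_I\int_{B_{1/4}\cap\{v>2K\sigma\}}v^2dxdt\le C\eta^2K^{-4/d}
  \quad\mbox{for all }K\ge2.
\end{equation}

{\em Step 3: the limit equation.} We choose $\theta''\le 1/16$ such that all functions $V$
in Lemma \ref{lem.pme} of the Appendix, with $C_1$ from \eqref{2.C1}, satisfy
\begin{equation}\label{2.mod}
  |V(x,0)-V(0,0)|\le\tfrac14\quad\mbox{for }|x|\le\theta''.
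\end{equation}
Fix $\theta\le\theta''$ and suppose that the conclusion fails for solutions $u^n$ with
$\eps_n\to0$. Then $\sigma_n\to0$. In the slow time $s=\sigma_nt$, define
$$
  V_n=\frac{v^n-b_0^n}{\eta_n},\quad P_n=\frac{p^n}{\eta_n},\quad
  \mu_n=\frac{\eta_n}{\sigma_n}\in(0,1],\quad
  D_n=\frac{v^n}{\sigma_n}=1-\mu_n+\mu_nV_n.
$$
Equation \eqref{2.v} becomes
\begin{equation}\label{2.Vn}
  \pa_sV_n=\frac\delta2\Delta\big((1-\mu_n+D_n)V_n\big)+\frac1\alpha\diver(D_n\na P_n).
\end{equation}
We work in $Q'=B_{1/4}\times(-\frac12,0)$ and pass to subsequences without relabeling. We
may assume that $\mu_n\to\mu\in[0,1]$.

By \eqref{2.win}, \eqref{2.C1}, and \eqref{2.grad}, $V_n$ is bounded in $L^\infty(L^2)$,
and $\na P_n$ and $(1+D_n)^{-1/2}\na V_n$ are bounded in $L^2(Q')$. Thus $V_n$ is bounded
in $L^2(W^{1,1})$, and $\pa_sV_n$ is bounded in $L^2(H^{-l})$ for $l>2+d/2$. By the
Aubin-Lions lemma, $V_n\to V$ in $L^1(Q')$ and in $C([-\frac12,0];H^{-l})$.

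The functions $V_n^2$ are equi-integrable in $Q'$. Indeed, on $\{D_n>2K\}$ we have
$0\le V_n\le v^n/\eta_n$, so \eqref{2.tail} bounds the integral of $V_n^2$ over this set by
$CK^{-4/d}$. On the complement, $V_n$ agrees with its truncation
$(\min\{D_n,2K\}-1+\mu_n)/\mu_n$. For fixed $K$, this truncation is bounded in
$L^\infty(L^2)\cap L^2(H^1)$ and hence in $L^{2+4/d}(Q')$. We conclude that $V_n\to V$ and
$D_n\to D=1-\mu+\mu V$ strongly in $L^2(Q')$.

Next, we partition the original time axis into intervals of length one. By the first
condition in \eqref{2.H}, $P_n$ differs from a function of $s$ alone by at most $C\eps_n$
in $L^2(Q')$. Hence $\na P_n\rightharpoonup0$ weakly in $L^2(Q')$, and the last term in
\eqref{2.Vn} vanishes in the limit. Therefore, $V$ satisfies the assumptions of Lemma
\ref{lem.pme}. In particular, it is continuous on
$\overline B_{1/8}\times[-\frac14,0]$. We write $V^0=V(\cdot,0)$.

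{\em Step 4: convergence at the final time.} In the slow time, $Q_\theta$ has vanishing
height, so convergence in $L^2(Q')$ does not suffice. Let
$g_n(0)=g_n'(0)=0$ and $g_n''(y)=(2-\mu_n+\mu_ny)^{-2}$, and define $g$ in the same way
with $\mu$. The function $G(y)=(\eta_n^2/\sigma_n)g_n((y-b_0^n)/\eta_n)$ satisfies
$G''(y)=\sigma_n/(y+\sigma_n)^2$ and $G'(b_0^n)=0$, so \eqref{2.G} holds. Take
$\zeta\in C_c^\infty(B_{1/8})$ with $\zeta=1$ in $B_{1/16}$, and let
$s_n\in[-\sigma_n,0]$ be arbitrary. For $s\in(-\frac14,0)$ and large $n$, inequality
\eqref{2.ent} yields
$$
  \int g_n(V_n(s_n))\zeta^2dx\le\int g_n(V_n(s))\zeta^2dx+C(|s|+\sigma_n).
$$
For a.e.\ $s$, we have $V_n(s)\to V(s)$ in $L^2(B_{1/4})$, and
$0\le g_n(V_n)\le V_n^2/2$. We let $n\to\infty$ and then $s\to0$ to find that
$$
  \limsup_{n\to\infty}\int g_n(V_n(s_n))\zeta^2dx\le\int g(V^0)\zeta^2dx.
$$
Furthermore, $V_n(s_n)\rightharpoonup V^0$ weakly in $L^2(B_{1/8})$, while
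$g_n(V^0)\to g(V^0)$ and $g_n'(V^0)\to g'(V^0)$ uniformly. The nonnegative relative entropy
therefore vanishes in the limit:
$$
  \int\big(g_n(V_n(s_n))-g_n(V^0)-g_n'(V^0)(V_n(s_n)-V^0)\big)\zeta^2dx\to0.
$$
Where $D_n(s_n)\le2K$, the expression in brackets is at least $c(K)|V_n(s_n)-V^0|^2$. As
the times $s_n$ are arbitrary,
\begin{equation}\label{2.final}
  \sup_{-\sigma_n\le s\le0}\int_{B_{1/16}\cap\{D_n(s)\le2K\}}|V_n(s)-V^0|^2dx\to0
  \quad\mbox{for each }K.
\end{equation}

We return to the original time. On $\{D_n>2K\}$, we have $|V_n-V^0|\le Cv^n/\eta_n$. So
\eqref{2.final} and \eqref{2.tail} with $I=[-1,0]$ give
$$
  \limsup_{n\to\infty}\int_{Q_\theta}\bigg|\frac{v^n-b_0^n}{\eta_n}-V^0\bigg|^2dxdt
  \le CK^{-4/d}.
$$
Letting $K\to\infty$ and using \eqref{2.mod}, we obtain
$\limsup E(v^n;0,\theta)/\eta_n\le1/4$. This contradicts $E(v^n;0,\theta)>\eta_n/2$.
\end{proof}

\subsection{Iteration}

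\begin{proposition}\label{prop.eps}
There exist $\eps_0>0$ and $\gamma_1\in(0,1)$ such that every solution in $Q_1$ satisfying
statement {\rm(b)} of Proposition \ref{prop.alt} fulfills
$\osc_{Q_r}u\le Cr^{\gamma_1}$ for $0<r\le1/2$.
\end{proposition}

\begin{proof}
Interchanging the species if necessary, we may assume that $u_1^*\ge u_2^*$, so that
$u_1^*\ge2m_0$. Let $\theta=\min\{\theta',\theta''\}$, take $\eps$ from Lemma
\ref{lem.slow}, and then take $\sigma_*\le\eps$ from Lemma \ref{lem.lin} (ii). Set
$m=\min\{m_0,\sigma_*/4\}$ and fix $z_0=(x_0,t_0)\in\overline Q_{1/2}$.

{\em Case 1: $u_2^*\le\sigma_*/2$.} For $\eta_0\le\sigma_*$ and $r_0\le1/4$ to be chosen,
let
$$
  r_k=\theta^kr_0,\qquad\eta_k=2^{-k}\eta_0,\qquad T_k=\sum_{l\ge k}\frac{r_l^2}{\eta_l}.
$$
The series converges because $2\theta^2<1$. We claim that \eqref{2.H} holds with $r=r_k$,
$\eta=\eta_k$, and $z=(x_0,t)$ for all $t\in[t_0-T_k,t_0]$.

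If the claim holds up to the index $k$, then, for $t\in[t_0-T_k,t_0]$ and $l\le k$,
$$
  |(u)_{z,r_{l+1}}-(u)_{z,r_l}|\le\theta^{-(d+2)/2}E(u;z,r_l)\le C\eta_l.
$$
The sum of these differences is at most $C\eta_0$. We fix $\eta_0$ so small that this sum
is at most $m/2$, and then $r_0$ so small that $T_0\le1/4$. All the cylinders involved now
lie in $Q_1$. Finally, we fix $\eps_0$ so small that, for all $t\in[t_0-T_0,t_0]$, the claim
holds for $k=0$ and $|(u)_{z,r_0}-u^*|\le m/2$.

For the induction step, let $t\in[t_0-T_{k+1},t_0]$. Then
$[t-r_k^2/\eta_k,t]\subset[t_0-T_k,t_0]$. Lemmas \ref{lem.lin} (ii) and \ref{lem.slow}
apply to the solution $u(x_0+r_k\,\cdot\,,t+r_k^2\,\cdot\,)$ and give the first two
conditions in \eqref{2.H} for the index $k+1$. The other two follow from
$|(u)_{z,r_{k+1}}-u^*|\le m$. This proves the claim, and hence
$E(u;z_0,r_k)\le C2^{-k}$.

{\em Case 2: $u_2^*>\sigma_*/2$.} Now $u_1^*,u_2^*\ge2m$. We iterate Lemma \ref{lem.lin}
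(i) at the point $z_0$, with $r_k=\theta_m^k/4$ and $\eta_k=2^{-k}\eta_0$. As in Case 1, the
mean values stay within distance $m$ of $u^*$ if $\eta_0$ and then $\eps_0$ are small.
Again, $E(u;z_0,r_k)\le C2^{-k}$.

In both cases, $E(u;z_0,r)\le Cr^{\gamma_1}$ for all $z_0\in\overline Q_{1/2}$ and
$r\le1/4$, with some $\gamma_1\in(0,1)$. The assertion follows from Campanato's
characterization of H\"older continuous functions \cite{Cam66}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.int}]
Take $\eps_0$ from Proposition \ref{prop.eps} and the corresponding $\rho$ from Proposition
\ref{prop.alt}. Let $u$ be a solution in $Q_2$. With $\ell=1-\rho$ and $R=\rho/4$, define
$$
  u^{(j)}(x,t)=\ell^{-j}u(R^jx,\ell^{-j}R^{2j}t),\quad j\ge0.
$$
If $u^{(j)}$ is a solution in $Q_2$ satisfying (a), then $u^{(j+1)}$ is a solution in $Q_2$
by \eqref{2.scal}, since $2R\le\rho$ and $4R^2/\ell\le\rho^2$. Let $j_*\le\infty$ be the
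first index for which (b) holds. For all finite $j\le j_*$, we have $w(u)\le\ell^j$ in
$Q_{2R^j}$. Thus $\osc_{Q_r}u\le Cr^{\gamma_0}$ for $R^{j_*}/2<r\le1$, where
$\gamma_0=\log\ell/\log R$. If $j_*<\infty$ and $r\le R^{j_*}/2$, Proposition
\ref{prop.eps} gives
$$
  \osc_{Q_r}u\le\ell^{j_*}\osc_{Q_{r/R^{j_*}}}u^{(j_*)}
  \le CR^{j_*\gamma_0}(r/R^{j_*})^{\gamma_1}.
$$
Hence $\osc_{Q_r}u\le Cr^\gamma$ for all $r\le1$, with $\gamma=\min\{\gamma_0,\gamma_1\}$.
Since $w(u)$ is comparable to $|u|$, we may translate this estimate to every point of the
smaller cylinder in the theorem and rescale by \eqref{2.scal}. This proves \eqref{1.hol}.

Finally, let $u_1u_2>0$ at some point. A constant linear change of unknowns makes $A(u)$
diagonal with positive entries at that point. By continuity, the transformed matrix is
positive definite in a neighborhood, and it is H\"older continuous. The linear Schauder
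theory for strongly parabolic systems in divergence form \cite{Cam66,GiSt82} shows that
$\na u$ is H\"older continuous there. Repeated differentiation gives $u\in C^\infty$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm.bdry}}\label{sec.bdry}

{\em Step 1: variable coefficients.} Consider the system
\begin{equation}\label{3.eq}
  \varrho(x)\pa_tu_i=\diver\big(u_iS(x)\na p_i\big),\qquad
  \|\varrho-1\|_{W^{1,\infty}}+\|S-\mathbb I\|_{W^{1,\infty}}\le\omega\le\tfrac12,
\end{equation}
where $S(x)\in\R^{d\times d}$ is symmetric. This class is preserved by translations and by
\eqref{2.scal} with $r\le1$. We claim that \eqref{1.hol}, with $r=1$, holds for bounded
weak solutions to \eqref{3.eq} if $\omega$ is small, depending only on $d$, $\alpha$,
$\beta$. The coefficients enter Section \ref{sec.int} in four places.
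\begin{itemize}
\item In \eqref{2.chain}, the first integral carries the weight $\varrho$, and products of
gradients are taken with respect to $S(x)$. The algebraic relations, including
\eqref{2.D}, hold for any scalar product. So Lemma \ref{lem.cacc} is unchanged.
\item In Proposition \ref{prop.alt}, $y_n$ is a supersolution to
$\varrho\pa_ty=\diver(\Lambda_nS\na y)$. Division by $\varrho$ produces a bounded
first-order term, which is permitted in the weak Harnack inequality \cite{Tru68}.
\item In Steps 1 and 2 of Lemma \ref{lem.slow}, we set
$b=\int\varrho v\varphi\,dx/\int\varrho\varphi\,dx$. The Laplacians of the cutoff functions
are replaced by $\diver(S\na\varphi)$ and $\diver(S\na\zeta^2)$, which are bounded and have
integral zero. So \eqref{2.win}-\eqref{2.tail} remain valid, with the weight $\varrho$ in
the entropies.
\item Proposition \ref{prop.alt} and Lemmas \ref{lem.lin} and \ref{lem.slow} are proved by
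contradiction. We add $\omega$ to the parameters that tend to zero, so that
$\varrho_n\to1$ and $S_n\to\mathbb I$ in $W^{1,\infty}$. The bounds on the time derivatives
hold for $\varrho_n$ times the unknown, which gives the same compactness. The limit
equations are unchanged. This includes the limit of \eqref{2.Vn}, because the change of
time does not affect $\varrho_n$ or $S_n$.
\end{itemize}
These three statements therefore hold for small $\omega$. The iteration uses them with
finitely many fixed choices of the parameters, and the claim follows.

{\em Step 2: reflection.} Let $x_0\in\pa\Omega$. We introduce coordinates $(y',y_d)$ near
$x_0$ in which $y_d$ is the distance to the boundary and the Euclidean metric is the identity
matrix at $x_0$. The metric is block diagonal in these coordinates. The no-flux problem takes
the form \eqref{3.eq} in a half-ball, with smooth $\varrho$ and smooth block-diagonal $S$,
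and with test functions that need not vanish on $\{y_d=0\}$.

Extend $u$, $\varrho$, and $S$ evenly in $y_d$. The extended coefficients are Lipschitz
continuous. Because of the block structure, the extension of $u$ is a bounded weak solution
in the full ball. After magnifying a ball of radius $cr$, we have $\omega\le Cr$, uniformly
in $x_0$. So Step 1 applies if $r\le r_\Omega$ and $r_\Omega$ is small.

Together with Theorem \ref{thm.int} at points of distance at least $cr$ from $\pa\Omega$,
this gives \eqref{1.hol} whenever $|x-y|+\sqrt{M|t-s|}\le cr$, for a smaller constant $c$.
For all other pairs of points, \eqref{1.hol} follows from $|u|\le M$.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of Theorem \ref{thm.time}}\label{sec.time}

We keep the normalization of Section \ref{sec.int} and allow the constants to depend on
$\Omega$. For the no-flux problem, \eqref{2.chain} holds with $\zeta=1$. Hence the masses are
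conserved, and $\int_\Omega h_L(u(t))dx$ is nonincreasing for every $L>0$ by Lemma
\ref{lem.w} (ii). It follows that $L(t)=\|w(u(t))\|_{L^\infty(\Omega)}$ is nonincreasing. Let
$\mathsf m=\|u^0\|_{L^1(\Omega)}$, which we may assume to be positive.

Fix $t>0$ and write $L=L(t)$. Let $r\le r_\Omega$ and $\tau=r^2/(2M_0L)$. Suppose that
$t>\tau$ and $L(t-\tau)\le2L$. Then Theorem \ref{thm.bdry} applies with $M=2M_0L$. Since $w$
is Lipschitz continuous, $w(u(t))\ge L/2$ in the intersection of $\Omega$ with a ball of
radius $cr$ around a maximum point. This yields $\mathsf m\ge c_1Lr^d$ for some $c_1>0$.

If $L\ge2\mathsf m/(c_1r_\Omega^d)$, the choice $r^d=2\mathsf m/(c_1L)$ is admissible and
contradicts the last inequality. For such $L$, we therefore have
$$
  \mbox{either}\quad t\le\tau(L)\quad\mbox{or}\quad L(t-\tau(L))>2L,\qquad
  \mbox{where }\tau(L)=C\mathsf m^{2/d}L^{-1-2/d}.
$$
We iterate this alternative backwards in time. Since $u$ is bounded, the first case occurs
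after finitely many steps. Thus $t\le\sum_{j\ge0}\tau(2^jL)\le C\tau(L)$, which proves
\eqref{1.smooth}.

Now let $\bar u_1,\bar u_2>0$, and let the constants also depend on $u^0$. Add the entropy
$h_1(u|\bar u)$ and its counterpart with the indices interchanged. The sum $h$ is comparable
to $|u-\bar u|^2$. By \eqref{2.D} and Poincar\'e's inequality,
$$
  \frac{d}{dt}\int_\Omega h\,dx\le-c\int_\Omega|\na u|^2dx\le-c\int_\Omega h\,dx.
$$
So $\|u(t)-\bar u\|_{L^2(\Omega)}$ decays exponentially. Theorem \ref{thm.bdry} bounds $u(t)$
in $C^\gamma(\overline\Omega)$ uniformly for $t\ge1$, and interpolation gives exponential
decay in $L^\infty(\Omega)$. Both densities are then positive for large times, and smoothness
follows from Theorem \ref{thm.int}.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{appendix}
\section{A uniform estimate for the limit equation}

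The limit equation in Lemma \ref{lem.slow} interpolates between the heat equation ($\mu=0$)
and the porous-medium equation ($\mu=1$). We need a modulus of continuity that does not depend
on $\mu$.

We use the following classical facts. A nonnegative distributional solution
$D\in L^2_{\rm loc}$ to $\pa_sD=\frac\delta2\Delta D^2$ is continuous \cite{DaKe93}. If it is
bounded in $L^\infty(L^2)$ on a cylinder, then it is bounded and H\"older continuous away from
the parabolic boundary; see \cite[Chapter 1]{DaKe07} and \cite{CaFr80,DiFr85}. The exponent and
the bounds depend only on $d$, $\delta$, the $L^\infty(L^2)$ norm, the cylinder, and the
distance to its parabolic boundary.

\begin{lemma}[Uniform modulus of continuity]\label{lem.pme}
Let $\mu\in[0,1]$ and $\|V\|_{L^\infty(-1/2,0;L^2(B_{1/4}))}\le C_1$. Assume that
$D=1-\mu+\mu V\ge0$ and
$$
  \pa_sV=\frac\delta2\Delta\big((1-\mu+D)V\big)\quad\mbox{in }B_{1/4}\times(-\tfrac12,0)
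$$
in the sense of distributions. Then $V$ is H\"older continuous in
$\overline B_{1/8}\times[-\frac14,0]$, with exponent and norm depending only on $d$, $\delta$,
and $C_1$.
\end{lemma}

\begin{proof}
If $\mu=0$, then $V$ solves the heat equation. Let $\mu>0$. Since
$\mu(1-\mu+D)V=D^2-(1-\mu)^2$, the function $D$ solves the porous-medium equation. Its H\"older
norm in $Q''=B_{3/16}\times(-\frac38,0)$ is therefore bounded independently of $\mu$. For any
fixed $\mu_0>0$, this proves the claim for $\mu\ge\mu_0$.

We also have $\|D-1\|_{L^2(Q'')}\le C\mu$. By the H\"older bound, we can fix $\mu_0$ such that
$|D-1|\le1/2$ in $Q''$ whenever $\mu<\mu_0$. In that case, $D$ is smooth in $Q''$, and $V$
solves the uniformly parabolic equation $\pa_sV=\delta\diver(D\na V)$. The De
Giorgi-Nash-Moser theorem bounds its H\"older norm in the smaller cylinder by its $L^2$ norm.
\end{proof}
\end{appendix}

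%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
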